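\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\scf}{\mathscr{F}}
\newcommand{\sch}{\mathscr{H}}
\newcommand{\scl}{\mathscr{L}}
\newcommand{\sco}{\mathscr{O}}
\newcommand{\scx}{\mathscr{X}}

\begin{document}

\title{Iwasawa $\mu$-invariants of modular forms of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N$ be prime. We show that for all but $(\log N)^{A(\varepsilon)}$ primes $p$, the analytic cyclotomic $\mu$-invariant vanishes for a proportion at least $\frac12-\varepsilon$ of the pairs formed by a weight two newform of level $N$ and a Teichm\"uller branch. Earlier results towards Greenberg's conjecture at non-Eisenstein primes $p\geq5$ fix the form and take $p$ large in terms of its periods. Our method does not involve the size of the periods. We bound the index of a lattice of modular symbols by Hadamard's inequality, and we prove that this index is finite by an effective linear independence theorem for twisted $L$-values.
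\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Greenberg's conjecture}

The Kubota--Leopoldt $p$-adic $L$-functions are nonzero modulo $p$, by a theorem of Ferrero and Washington \cite{FW}. The same is expected for a cusp form with irreducible residual Galois representation; this is the analytic form of Greenberg's conjecture \cite{Gr}. The question also bears on the Iwasawa theory of overconvergent forms. Hansen \cite{Han} interpolated Kato's zeta elements over the eigencurve, and proved that they are nonzero at suitable classical points by relating them to complex $L$-values. A non-classical point has no such $L$-values. Nonvanishing modulo $p$, however, passes from a form to the forms congruent to it (see \cite{EPW} for Hida families).

There has been much recent progress. He and Yan \cite{HY} prove the conjecture in weight two for $p=2,3$, and Lin and Yin \cite{LY} treat elliptic curves at Eisenstein primes. For a fixed elliptic curve and all large ordinary $p$, Chakravarthy \cite{Cha} proved $\mu\leq1$, and Geng and Zhai \cite{GZ} proved $\mu=0$. For a fixed weight two newform and all large $p$, Pa\c{s}ol and \c{T}urca\c{s} \cite{PT} bound the average of $\mu$ over a Galois orbit by a constant less than one. The last three works find a nonzero algebraic integer which is divisible by $p^{\mu}$ and has small complex absolute value. That integer is a sum of integrals of the form divided by a period. So $p$ must be large compared to the reciprocal of the period, which is in general as large as a power of the level.

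In this article we reach primes as small as a power of the logarithm of the level, by treating all forms of one level together.

Fix a prime $N$ such that $X_0(N)$ has genus $g\geq1$, and let $\scf$ be the set of the $g$ normalized newforms in $S_2(\Gamma_0(N))$. For each prime $p$, fix an embedding of $\overline{\Q}\subset\C$ into $\overline{\Q}_p$. Suppose $p\nmid2N(N-1)$, and let $\Delta\subset\Z_p^{\times}$ be the group of $(p-1)$st roots of unity. A \emph{branch} is a character $\psi:\Delta\to\Z_p^{\times}$. If $f\in\scf$ is ordinary at $p$, we write $\mu(f,\psi)$ for the $\mu$-invariant of the $\psi$-branch of its $p$-adic $L$-function. Otherwise $\mu(f,\psi)$ denotes the least $\mu$-invariant of a Mazur--Tate element of $f$ on that branch. In both cases we use cohomological periods; the definitions are recalled in \S2.2.

\begin{defn}
A form $f\in\scf$ is \emph{isolated at $p$} if no other form in $\scf$ has the same $q$-expansion modulo the maximal ideal of $\overline{\Z}_p$. We write $\scf_p$ for the set of these forms.
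\end{defn}

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $p\nmid2N(N-1)$, and let $s$ divide $p-1$. Then $\mu(f,\psi)$ is a nonnegative integer for all $f\in\scf_p$ and all $\psi$, and
\[
\frac{1}{gs}\sum_{f\in\scf_p}\ \sum_{\psi^s=1}\mu(f,\psi)\ \leq\ 1-\frac{\log s}{2\log p}+\frac{4\log\log(Np)+C}{\log p}.
\]
\end{thm}

An estimate with essentially the same main term, for one Galois orbit and with an error term depending on the form, is Theorem 4 of \cite{PT}. What is new in Theorem \ref{main} is that the level enters only through $\log\log N$. Congruences between the forms in $\scf$ are rare for all but $O(\log N)$ primes, and so we obtain the following result.

\begin{cor}\label{half}
For every $\varepsilon>0$ there is a constant $A=A(\varepsilon)$ such that, for every $N$ as above, the following statements hold for all but at most $(\log N)^A$ primes $p$.

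\emph{i.} We have $\mu(f,\psi)=0$ for at least $(\frac12-\varepsilon)g(p-1)$ of the $g(p-1)$ pairs $(f,\psi)$.

\emph{ii.} More generally, for every $s\mid p-1$ we have $\mu(f,\psi)=0$ for at least $\big(\frac{\log s}{2\log p}-\varepsilon\big)gs$ of the pairs with $\psi^s=1$.

\emph{iii.} On the trivial branch, we have $\mu(f,1)\leq1$ for at least $(\frac12-\varepsilon)g$ forms $f$.
\end{cor}

Since $p\nmid N-1$, the residual representations here are irreducible \cite{Maz}. So when $f$ is ordinary and $\mu(f,\psi)=0$, the results of \cite{EPW} give the same vanishing throughout the Hida family of $f$.

\subsection{Generating homology by Teichm\"uller sums}

We deduce Theorem \ref{main} from a statement about homology. Set $H=H_1(X_0(N)(\C),\Z)$, and let $\iota$ be the involution of $H$ induced by $z\mapsto-\bar z$. For $x\in\Z[\frac1p]$, the path from $0$ to $x$ defines a class $\{0,x\}\in H$. It depends only on the image of $x$ in $\Q_p/\Z_p$, and $\iota\{0,x\}=\{0,-x\}$.

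Let $G$ be the quotient of $\Delta$ of order $s$, and set
\[
\sch=\big\{(x_\gamma)_{\gamma\in G}\in H^{G}\ \big|\ x_{-\gamma}=\iota x_\gamma\text{ for all }\gamma\big\}.
\]
Here $H^G$ is the product of copies of $H$ indexed by $G$. For $q=p^n$ with $n\geq2$ and $a\in(\Z/q\Z)^{\times}$, define $v(a)\in\sch$ by
\[
v(a)_\gamma=\sum_{\eta\in\Delta,\ \eta\mapsto\gamma}\{0,\eta a/q\}.
\]
Let $\scl_n\subset\sch$ be the subgroup generated by the differences $v(a)-v(a')$ with $a\equiv a'\bmod q/p$.

\begin{thm}\label{index}
There are absolute constants $C_1,C_2$ such that if $p\nmid2N$ and $\log q\geq C_1(\log Np)^4$, then $\scl_n$ has finite index in $\sch$, and
\[
[\sch:\scl_n]\leq\Big(\frac{C_2\,p\log q}{\sqrt s}\Big)^{gs}.
\]
\end{thm}

The vectors $v(a)$ are short when written in terms of Manin symbols, so the bound follows from Hadamard's inequality once the index is known to be finite. The work lies in proving finiteness for a value of $q$ with $\log q$ small. This comes from the next theorem.

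\begin{thm}\label{indep}
Suppose $p\nmid2N$ and $\log q\geq C_1(\log Np)^4$. Let $\psi$ be a complex character of $\Delta$, and let $\scx$ be the set of primitive Dirichlet characters $\chi$ modulo $q$ with $\chi|_\Delta=\psi$. Then the $g$ functions
\[
\scx\to\C,\qquad\chi\mapsto L(f,\chi,1)\qquad(f\in\scf)
\]
are linearly independent.
\end{thm}

The first moment we use is Rohrlich's \cite{Roh}, and the idea of recovering a form from such moments is due to Luo and Ramakrishnan \cite{LR}. The main obstacle is that an element of $\Delta$ may be congruent modulo $q/p$ to a rational number of small height. Liouville's inequality excludes this only when $\log q\gg p$, and in that range Theorem \ref{index} is too weak to force any $\mu$-invariant to vanish. We therefore allow such congruences. As in \cite[Lemma 3.1]{GZ} and \cite[\S4.2]{PT}, the rational numbers in question generate a group of small rank. Hence they involve few primes, and we keep the Euler factors at those primes intact throughout the argument.

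\subsection{A conjecture}

These results fall well short of Greenberg's conjecture. They do not give $\mu=0$ for any specified form, or on the trivial branch. For fixed $p$ and growing $N$, Theorem \ref{main} bounds the average by $O(\log\log N)$ only. The proportion $\frac12$ is the limit of the method, since for $s=p-1$ the vectors $v(a)$ have $p-1$ components. The full conjecture at level $N$ would follow from the next statement, a variant of Sun's homology generation conjecture (see \cite[\S1.4]{HY}).

\begin{conjecture}
If $p\nmid2N(N-1)$, then $[\sch:\scl_n]$ is prime to $p$ for all large $n$.
\end{conjecture}

\subsection*{Notation}

Implied constants in $\ll$ and $O(\cdot)$ are absolute. We write $d(m)$ for the number of divisors of $m$ and $\tau(\chi)$ for the Gauss sum of $\chi$. The valuation on $\overline{\Q}_p$ satisfies $v_p(p)=1$. For $f\in\scf$ with Fourier coefficients $a_f(m)$, we set $\lambda_f(m)=a_f(m)/\sqrt m$. These numbers are real and multiplicative in $m$, and $|\lambda_f(m)|\leq d(m)\ll m^{1/6}$.

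\section{Background on modular symbols}

\subsection{Manin symbols}

Let $H'$ be the first homology of $X_0(N)(\C)$ relative to the cusps. It is a free abelian group, and it contains $H$ as a saturated subgroup. Set $P=\mathbf P^1(\Z/N\Z)$. The genus formula gives $g\geq(N-13)/12$, so
\begin{equation}\label{genus}
|P|=N+1\leq26g.
\end{equation}

\begin{lem}[Manin]\label{manin}
There is a surjection $\xi:\Z^P\to H'$ with the following properties.

\emph{i.} The kernel of $\xi\otimes\Q$ is spanned by vectors in $\ker\xi$ of $\ell^1$-norm at most $3$.

\emph{ii.} For integers $0<a<q$, the class $\{0,a/q\}$ is the image of a vector of $\ell^1$-norm $O(\log q)$.
\end{lem}

\emph{Proof.} See \cite[\S1]{Man}. The vectors in i. are the two-term and three-term relations. The vector in ii. comes from the continued fraction of $a/q$, which has $O(\log q)$ terms. $\square$

\medskip
Let $R$ be a ring, $\theta:H\to R$ a homomorphism, and $\psi:G\to R^{\times}$ a character. We define
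\[
\Phi_{\theta,\psi}:\sch\to R,\qquad\Phi_{\theta,\psi}(x)=\sum_{\gamma\in G}\psi(\gamma)\theta(x_\gamma).
\]
Regarding $\psi$ as a character of $\Delta$, we have
\begin{equation}\label{phiv}
\Phi_{\theta,\psi}(v(a))=\sum_{\eta\in\Delta}\psi(\eta)\,\theta(\{0,\eta a/q\}).
\end{equation}

\begin{lem}\label{dual}
Let $p$ be odd, and let $k$ be $\C$ or a field of characteristic $p$. The map $(\theta_\psi)_\psi\mapsto\sum_\psi\Phi_{\theta_\psi,\psi}$ is an isomorphism
\[
\bigoplus_{\psi:G\to k^{\times}}\big\{\theta\in\mathrm{Hom}(H,k)\mid\theta\circ\iota=\psi(-1)\theta\big\}\overset{\sim}{\longrightarrow}\mathrm{Hom}(\sch,k).
\]
In particular, $\sch$ has rank $gs$.
\end{lem}

\emph{Proof.} The field $k$ contains $s$ distinct $s$th roots of unity. So the same formula identifies $\bigoplus_\psi\mathrm{Hom}(H,k)$ with $\mathrm{Hom}(H^G,k)$. The group $\sch$ is the fixed subgroup of the involution $j:(x_\gamma)\mapsto(\iota x_{-\gamma})$ of $H^G$. Since $2$ is invertible in $k$, restriction identifies the $j$-invariant functionals with $\mathrm{Hom}(\sch,k)$. Composition with $j$ replaces $\theta_\psi$ by $\psi(-1)\theta_\psi\circ\iota$, which proves the first claim. The second follows because both eigenspaces of $\iota$ on $H\otimes\C$ have dimension $g$. $\square$

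\subsection{The $\mu$-invariants}

In this subsection $p\nmid2N(N-1)$. For $f\in\scf$, let $\varphi_f^{\pm}:H\to\overline{\Z}_p$ be a Hecke eigenfunctional with the eigenvalues of $f$, satisfying $\varphi_f^{\pm}\circ\iota=\pm\varphi_f^{\pm}$ and taking at least one unit value. It is unique up to a unit. The difference of the two cusps has order dividing $N-1$ in the Jacobian \cite{Maz}, so integration from $\infty$ to $0$ defines an element $\{\infty,0\}\in\frac1{N-1}H$. We set $\{\infty,x\}=\{\infty,0\}+\{0,x\}$. For a branch $\psi$, an integer $n\geq0$ and $a\in\Z_p^{\times}$, put
\[
M_n(a)=\sum_{\eta\in\Delta}\psi(\eta)\,\varphi_f^{\psi(-1)}(\{\infty,\eta a/p^n\})\in\overline{\Z}_p.
\]
For $n\geq1$, these numbers are the coefficients of the Mazur--Tate elements of $f$ on the branch $\psi$.

Suppose $f$ is ordinary, and let $\alpha$ be the unit root of $X^2-a_f(p)X+p$. The $\psi$-branch of the $p$-adic $L$-function of $f$ is the measure on $1+p\Z_p$ given by
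\begin{equation}\label{measure}
a+p^n\Z_p\ \mapsto\ \alpha^{-n}M_n(a)-\alpha^{-n-1}M_{n-1}(a)\qquad(n\geq1);
\end{equation}
see \cite{MTT}. Its $\mu$-invariant $\mu(f,\psi)$ is the infimum of the valuations of the numbers \eqref{measure}. If $f$ is not ordinary, $\mu(f,\psi)$ is the infimum of $v_p(M_n(a))$ over all $n\geq1$ and all $a$.

\begin{lem}\label{divis}
There is a finite unramified extension of $\Q_p$, with ring of integers $\sco$, such that the following hold for all $f\in\scf_p$ and all $\psi$ with $\psi^s=1$.

\emph{i.} The functionals $\varphi_f^{\pm}$ may be chosen with values in $\sco$, and $\mu(f,\psi)\in\Z_{\geq0}\cup\{\infty\}$.

\emph{ii.} Write $\Phi_{f,\psi}=\Phi_{\theta,\psi}$ with $\theta=\varphi_f^{\psi(-1)}$. Then $\Phi_{f,\psi}(\scl_n)\subset p^{\mu(f,\psi)}\sco$ for all $n\geq2$.
\end{lem}

\emph{Proof.} The inertia group at $p$ permutes $\scf$ and preserves reductions of $q$-expansions. It therefore fixes every isolated form. So the coefficients of these forms lie in an unramified ring $\sco$, and their eigenfunctionals can be defined over $\sco$. In the ordinary case $\alpha\in\sco$ by Hensel's lemma. This proves i.

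Let $a\equiv a'\bmod p^{n-1}$. By \eqref{phiv},
\[
\Phi_{f,\psi}(v(a)-v(a'))=M_n(a)-M_n(a').
\]
If $f$ is not ordinary, ii. follows from the definition. Suppose $f$ is ordinary. Since $M_n(\eta a)=\psi(\eta)^{-1}M_n(a)$ for $\eta\in\Delta$, we may assume $a,a'\in1+p\Z_p$. As $M_{n-1}(a)=M_{n-1}(a')$, the number $M_n(a)-M_n(a')$ is $\alpha^n$ times a difference of two values of \eqref{measure}. $\square$

\subsection{Congruences}

\begin{lem}\label{cong}
We have $\sum_p(g-|\scf_p|)\log p\leq6g\log N$, the sum being over all primes.
\end{lem}

\emph{Proof.} A form in $S_2(\Gamma_0(N))$ is determined by its coefficients of index at most $(N+1)/6$. So there are $m_1,\dots,m_g\leq(N+1)/6$ for which the matrix $U=(a_f(m_j))_{f,j}$ is invertible. Its entries satisfy $|a_f(m_j)|\leq2m_j\leq N$. The matrix $U^{t}U$ has entries in $\Z$, and Hadamard's inequality gives
\[
1\leq\det(U^tU)\leq(gN^2)^g\leq N^{3g}.
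\]
Suppose the forms in $\scf$ fall into $c$ congruence classes at $p$. Then the reduction of $U$ has $c$ distinct rows, so $U^tU$ has rank at most $c$ modulo $p$. Hence $p^{g-c}$ divides $\det(U^tU)$. A class with $e\geq2$ members satisfies $e\leq2(e-1)$, so $g-|\scf_p|\leq2(g-c)$. Summing over $p$ gives the lemma. $\square$

\section{Linear independence of twisted $L$-values}

In this section we prove Theorem \ref{indep}. Let $K\geq1$ be a large absolute constant, to be chosen at the end. We set
\[
Y=\log(Np),\qquad B=\exp(KY^3),\qquad Q=q/p,
\]
and assume $\log q\geq20KY^4$. In particular $q\geq B^{18}$ and $n\geq2$. We write $\E$ for the average over $\chi\in\scx$.

The set $\scx$ is stable under multiplication by the characters modulo $Q$ which are trivial on $\Delta$. Consequently, for $r\in\Z_p^{\times}$,
\begin{equation}\label{orth}
\E\,\chi(r)=0\quad\text{unless $r$ is congruent modulo $Q$ to an element of $\Delta$.}
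\end{equation}

\subsection{A first moment}

For $f\in\scf$, set $A_f(\chi)=\sum_{m\leq B}\lambda_f(m)\chi(m)m^{-1/2}$.

\begin{lem}\label{moment}
For every $f\in\scf$ and every integer $b$,
\[
\E\,\big(L(f,\chi,1)-A_f(\chi)\big)\overline{\chi(b)}\ \ll\ Np^2B^{-1/3}.
\]
\end{lem}

\emph{Proof.} We may assume $p\nmid b$. Let $X=q^{4/3}$ and $X'=Nq^{2/3}/4\pi^2$. The functional equation gives
\[
L(f,\chi,1)=\sum_{m\geq1}\frac{\lambda_f(m)\chi(m)}{\sqrt m}e^{-m/X}+w_f\,\chi(N)\frac{\tau(\chi)^2}{q}\sum_{m\geq1}\frac{\lambda_f(m)\overline{\chi(m)}}{\sqrt m}e^{-m/X'},
\]
where $w_f=\pm1$. We use the bound $\lambda_f(m)/\sqrt m\ll m^{-1/3}$ throughout.

In the first sum, the terms with $m\leq B$ give $A_f(\chi)+O(B^2/X)$. After multiplying by $\overline{\chi(b)}$ and averaging, \eqref{orth} confines the other terms to $p-1$ residue classes modulo $Q$. In each class the least $m>B$ contributes $O(B^{-1/3})$, and the rest contribute
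\[
\ll\sum_{j\geq1}(jQ)^{-1/3}e^{-jQ/X}\ll X^{2/3}/Q=pq^{-1/9}.
\]

For the second sum, write $\tau(\chi)^2=\sum_{t\bmod q}\chi(t)\,\mathrm{Kl}(1,t;q)$. For $p\nmid t$, the Kloosterman sum satisfies $|\mathrm{Kl}(1,t;q)|\leq2\sqrt q$, because $q$ is a power of an odd prime \cite[Chapter 12]{IK}. For any $r\in\Z_p^{\times}$, at most $p^2$ classes $t$ have $\E\,\chi(tr)\neq0$, by \eqref{orth}. Hence $|\E\,\tau(\chi)^2\chi(r)|\leq2p^2\sqrt q$, and the second sum contributes
\[
\ll p^2q^{-1/2}(X')^{2/3}\ll Np^2q^{-1/18}.
\]
Since $q\geq B^{18}$, all these errors are $O(Np^2B^{-1/3})$. $\square$

\subsection{Rational numbers close to roots of unity}

Let $\mathscr R$ be the set of fractions $m/m'$, with $1\leq m,m'\leq B$ prime to $p$, which are congruent modulo $Q$ to an element of $\Delta$. Let $S$ consist of $N$, $p$, and all primes $\ell$ such that $v_\ell(r)\neq0$ for some $r\in\mathscr R$. Set
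\[
Z=Np\prod_{\ell\in S}(1-\ell^{-1/4})^{-1}.
\]

\begin{lem}\label{small}
We have $\log Z\ll K^{-1/4}\log B$.
\end{lem}

\emph{Proof.} Put $h=\lfloor\log_2p\rfloor+1$. Our assumption on $q$ gives $Q>B^{2h}$. Suppose $\mathscr R$ contained $h$ multiplicatively independent elements. The products over their subsets would be $2^h>p$ distinct fractions, with numerators and denominators at most $B^h$, each congruent modulo $Q$ to an element of $\Delta$. Two of them, say $u/v$ and $u'/v'$, would be congruent. Then $Q$ would divide $uv'-u'v$, which is nonzero and of absolute value less than $B^{2h}$. This is impossible.

So a maximal multiplicatively independent subset of $\mathscr R$ has fewer than $h$ elements. Every $r\in\mathscr R$ has a positive power in the group generated by this subset. Hence every prime of $S$ other than $N$ and $p$ divides the numerator or the denominator of one of its members. It follows that
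\[
|S|\leq2+2h\log_2B\ll KY^4,
\]
and therefore
\[
\log Z\ll Y+\sum_{\ell\in S}\ell^{-1/4}\ll Y+|S|^{3/4}\ll K^{3/4}Y^3=K^{-1/4}\log B.\qquad\square
\]

Thus, by taking $K$ large, we can make any fixed power of $Z$ smaller than any fixed positive power of $B$, uniformly in $N$ and $p$.

Let $\langle S\rangle$ be the set of positive integers all of whose prime factors lie in $S$. For $T\geq1$, define
\[
E_f^{T}(\chi)=\sum_{t\in\langle S\rangle,\ t\leq T}\frac{\lambda_f(t)\chi(t)}{\sqrt t},
\]
and let $E_f(\chi)$ be the same sum without the condition $t\leq T$. Then $E_f(\chi)$ is the product of the Euler factors of $L(f,\chi,1)$ at the primes in $S$. The bound $|\lambda_f(t)|\leq d(t)$ gives
\begin{equation}\label{euler1}
\sum_{t\in\langle S\rangle}|\lambda_f(t)|\,t^{-1/4}\leq Z^2.
\end{equation}
Each Euler factor has absolute value at least $(1+\ell^{-1/2})^{-2}$. We conclude that
\begin{equation}\label{euler2}
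Z^{-2}\leq|E_f(\chi)|\leq Z^2,\qquad|E_f(\chi)-E_f^T(\chi)|\leq Z^2T^{-1/4}.
\end{equation}

The next lemma says that the forms in $\scf$ are separated by a few coefficients of index prime to $S$. Set $M=B^{1/10}$, and write $(k,S)=1$ if no prime in $S$ divides $k$.

\begin{lem}\label{rs}
There is an absolute constant $C_3$ such that, if $K$ is large enough, then for all complex numbers $(z_f)_{f\in\scf}$,
\[
\sum_{k\leq2M,\ (k,S)=1}\Big|\sum_{f}z_f\lambda_f(k)\Big|^2\ \gg\ Z^{-C_3}M\sum_f|z_f|^2.
\]
\end{lem}

\emph{Proof.} Fix a nonzero smooth function $W:\mathbf R\to[0,1]$ supported in $[1,2]$. For $f,f'\in\scf$ we have
\[
\sum_{(k,S)=1}\frac{\lambda_f(k)\lambda_{f'}(k)}{k^{u}}=\frac{L^S(f\times f',u)}{\zeta^S(2u)},
\]
where the superscript removes the Euler factors at $S$. The Rankin--Selberg function $L(f\times f',u)$ is entire if $f\neq f'$. If $f=f'$, its only pole in $\mathrm{Re}\,u\geq\frac34$ is a simple one at $u=1$, with residue $\gg N^{-1}$ by \cite{HL}. Away from this pole, it is bounded in $\mathrm{Re}\,u\geq\frac34$ by a fixed power of $N(2+|u|)$ \cite[Chapter 5]{IK}. Removing the Euler factors at $S$ multiplies this bound by at most $Z^4$, and multiplies the residue by at least $Z^{-4}$. The factor $\zeta^S(2u)$ is bounded above and below in this half-plane.

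Mellin inversion and a shift of the contour to $\mathrm{Re}\,u=\frac34$ now give
\[
\sum_{(k,S)=1}\lambda_f(k)\lambda_{f'}(k)W(k/M)=\mathbf 1_{f=f'}R_fM+O\big(Z^{O(1)}M^{3/4}\big),\qquad R_f\gg Z^{-5}.
\]
Multiply by $z_f\overline{z_{f'}}$ and sum over $f$ and $f'$. Since $g\leq Z$, the total error is $O(Z^{O(1)}M^{3/4}\sum|z_f|^2)$. By Lemma \ref{small}, this is at most half of the main term when $K$ is large. $\square$

\subsection{Proof of Theorem \ref{indep}}

Suppose that $\sum_fc_fL(f,\chi,1)=0$ for all $\chi\in\scx$, with $\sum_f|c_f|^2=1$. Note that $\sum_f|c_f|\leq Z$. Fix $k\leq2M$ with $(k,S)=1$, and set
\[
G_k(\chi)=\sum_fc_f\lambda_f(k)E_f(\chi),\qquad G_k^T(\chi)=\sum_fc_f\lambda_f(k)E_f^T(\chi).
\]
Take $T=B^{1/2}$, so that $kT\leq B$. The function $\chi(k)G_k^T(\chi)$ is a linear combination of the functions $\chi(kt)$ with $t\in\langle S\rangle$ and $t\leq T$. By \eqref{euler1}, the absolute values of its coefficients add up to at most $Z^3d(k)$. Multiply the assumed relation by the complex conjugate of this function and average. Lemma \ref{moment} gives
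\begin{equation}\label{step}
\E\Big(\sum_fc_fA_f(\chi)\Big)\overline{\chi(k)G_k^T(\chi)}\ \ll\ Z^6d(k)B^{-1/3}.
\end{equation}

Now expand the left side. Suppose $\E\,\chi(m)\overline{\chi(kt)}\neq0$ for some $m\leq B$ and some $t$ as above. Then $m/kt\in\mathscr R$ by \eqref{orth}. By the definition of $S$, this forces $m=kt'$ with $t'\in\langle S\rangle$. For such $m$ we have $\lambda_f(m)=\lambda_f(k)\lambda_f(t')$. So the left side of \eqref{step} equals
\[
k^{-1/2}\,\E\,G_k^{B/k}(\chi)\overline{G_k^T(\chi)}.
\]
Since $B/k\geq T$, \eqref{euler2} shows that $G_k^{B/k}(\chi)$ and $G_k^T(\chi)$ both differ from $G_k(\chi)$ by at most $Z^3d(k)B^{-1/8}$. All three numbers have absolute value at most $Z^3d(k)$. Therefore
\[
\E\,|G_k(\chi)|^2\ \ll\ Z^6d(k)^2\big(k^{1/2}B^{-1/3}+B^{-1/8}\big)\ \ll\ Z^6B^{-1/12},
\]
where the last step uses $d(k)^2\ll k^{1/3}$ and $k\leq2B^{1/10}$.

On the other hand, for each $\chi$ we may apply Lemma \ref{rs} with $z_f=c_fE_f(\chi)$. By \eqref{euler2} we have $\sum_f|z_f|^2\geq Z^{-4}$. Averaging over $\chi$, we obtain
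\[
Z^{-C_3-4}M\ \ll\sum_{k\leq2M,\ (k,S)=1}\E\,|G_k(\chi)|^2\ \ll\ MZ^6B^{-1/12}.
\]
Thus $B^{1/12}\ll Z^{C_3+10}$. This contradicts Lemma \ref{small} once $K$ is a sufficiently large absolute constant. The theorem follows, with $C_1=20K$. $\square$

\section{Applications to $p$-adic $L$-functions}

\subsection{The index of $\scl_n$}

In this subsection we prove Theorem \ref{index}.

\begin{prop}\label{finite}
If $p\nmid2N$ and $\log q\geq C_1(\log Np)^4$, then $\scl_n$ has rank $gs$.
\end{prop}

\emph{Proof.} Let $\Phi:\sch\to\C$ be a homomorphism which kills $\scl_n$. We must show that $\Phi=0$. By Lemma \ref{dual}, we may write $\Phi=\sum_\psi\Phi_{\theta_\psi,\psi}$ with $\theta_\psi\circ\iota=\psi(-1)\theta_\psi$.

Fix $\psi$, and let $\chi$ be a primitive character modulo $q$ with $\chi|_\Delta=\psi^{-1}$. Since $\chi$ sums to zero on each residue class modulo $q/p$, the element $\sum_a\overline{\chi(a)}v(a)$ lies in $\scl_n\otimes\C$. By \eqref{phiv} and the orthogonality of the characters of $\Delta$,
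\[
0=\Phi\Big(\sum_a\overline{\chi(a)}v(a)\Big)=(p-1)\,\theta_\psi(y_\chi),\qquad\text{where }y_\chi=\sum_a\overline{\chi(a)}\{0,a/q\}.
\]
By the Eichler--Shimura isomorphism, there are complex numbers $c_f$ such that
\[
\theta_\psi(x)=\sum_fc_f\int_x2\pi if(z)\,dz
\]
for all $x\in H\otimes\C$ with $\iota x=\psi(-1)x$. The class $y_\chi$ lies in this eigenspace, and Birch's formula \cite[\S I.8]{MTT} gives
\[
\int_{y_\chi}2\pi if(z)\,dz=\tau(\overline\chi)L(f,\chi,1).
\]
So $\sum_fc_fL(f,\chi,1)=0$ for all such $\chi$, and Theorem \ref{indep} shows that every $c_f$ is zero. As $\theta_\psi$ also vanishes on the other eigenspace of $\iota$, we get $\theta_\psi=0$. $\square$

\medskip
\emph{Proof of Theorem \ref{index}.} Let $V=(\Z^P)^G$, with its standard Euclidean norm, and let $\xi^G:V\to(H')^G$ be the surjection given by Lemma \ref{manin}. Let $V_0\subset V$ be the preimage of $\sch$.

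By Proposition \ref{finite}, we may choose $gs$ linearly independent elements among the generators $v(a)-v(a')$ of $\scl_n$. Each has $s$ components, and each component is a signed sum of $2(p-1)/s$ symbols $\{0,b/q\}$. By Lemma \ref{manin}.ii, these elements have lifts to $V_0$ of norm
\[
\ll\sqrt s\cdot\frac ps\log q=\frac{p\log q}{\sqrt s}.
\]
By Lemma \ref{manin}.i, we may also choose vectors in $\ker\xi^G$ of norm at most $3$ which form a basis of $(\ker\xi^G)\otimes\Q$. By \eqref{genus}, there are at most $26gs$ of them.

Together these two families form a basis of $V_0\otimes\Q$. Let $V_1\subset V_0$ be the lattice they span. The map $\xi^G$ sends $V_0$ onto $\sch$ and $V_1$ into $\scl_n$, so
\[
[\sch:\scl_n]\leq[V_0:V_1]=\frac{\mathrm{covol}(V_1)}{\mathrm{covol}(V_0)},
\]
with covolumes taken in $V_0\otimes\mathbf R$. The Gram determinant of $V_0$ is a positive integer, so $\mathrm{covol}(V_0)\geq1$. By Hadamard's inequality, $\mathrm{covol}(V_1)$ is at most the product of the norms of the basis vectors. This product is at most $3^{26gs}\big(O(p\log q/\sqrt s)\big)^{gs}$, as required. $\square$

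\subsection{Vanishing of $\mu$-invariants}

\emph{Proof of Theorem \ref{main}.} Let $q=p^n$ be the least power of $p$ with $\log q\geq C_1(\log Np)^4$. Then $\log q\ll(\log Np)^4$. Take $\sco$ and $\Phi_{f,\psi}$ as in Lemma \ref{divis}, and consider the map
\[
\Psi=(\Phi_{f,\psi}):\ \sch\otimes\sco\longrightarrow\bigoplus_{f\in\scf_p}\ \bigoplus_{\psi^s=1}\sco.
\]
For either sign, the reductions modulo $p$ of the functionals $\varphi_f^{\pm}$ with $f\in\scf_p$ are nonzero Hecke eigenvectors with distinct systems of eigenvalues. They are therefore linearly independent. By Lemma \ref{dual}, so are the reductions of all the $\Phi_{f,\psi}$. Hence $\Psi$ is surjective, by Nakayama's lemma.

By Lemma \ref{divis}.ii, $\Psi$ induces a surjection
\[
(\sch/\scl_n)\otimes\sco\ \twoheadrightarrow\ \bigoplus_{f\in\scf_p}\ \bigoplus_{\psi^s=1}\sco/p^{\mu(f,\psi)}\sco.
\]
Since $\sco$ is unramified, the left side has length $v_p([\sch:\scl_n])$. Theorem \ref{index} now gives
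\[
\sum_{f\in\scf_p}\ \sum_{\psi^s=1}\mu(f,\psi)\ \leq\ \frac{\log[\sch:\scl_n]}{\log p}\ \leq\ gs\cdot\frac{\log p-\frac12\log s+4\log\log(Np)+O(1)}{\log p}.
\]
This is the stated inequality. Taking $s=p-1$ shows that each $\mu(f,\psi)$ is finite, and so it is an integer by Lemma \ref{divis}.i. $\square$

\medskip
\emph{Proof of Corollary \ref{half}.} Put $\delta=\varepsilon/3$. Since $N\geq11$, we may choose $A_0=A_0(\varepsilon)$ so that $p\geq(\log N)^{A_0}$ implies
\[
\frac{4\log\log(Np)+C}{\log p}\leq\delta\qquad\text{and}\qquad\frac{\log(p-1)}{2\log p}\geq\frac12-\delta.
\]
We discard three sets of primes: those below $(\log N)^{A_0}$, those dividing $2N(N-1)$, and those with $|\scf_p|<(1-\delta)g$. The second set has $O(\log N)$ elements. By Lemma \ref{cong}, the third has $O(\delta^{-1}\log N)$ elements. So at most $(\log N)^A$ primes are discarded, for a suitable $A=A(\varepsilon)$.

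Let $p$ be any other prime. There are at least $(1-\delta)gs$ pairs $(f,\psi)$ with $f\in\scf_p$ and $\psi^s=1$. Their $\mu$-invariants are nonnegative integers, so by Theorem \ref{main} at most $\big(1-\frac{\log s}{2\log p}+\delta\big)gs$ of them are nonzero. This proves ii., and i. follows on taking $s=p-1$.

Finally take $s=1$. By Theorem \ref{main}, at most $\frac12(1+\delta)g$ forms in $\scf_p$ have $\mu(f,1)\geq2$. This proves iii. $\square$

\end{document}
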